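\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{qst}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}

\title{Nonisometric isomorphisms of $L^p$-groupoid algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

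\begin{abstract}
Let $\G$ and $\Hh$ be minimal, effective, second countable Hausdorff \'etale groupoids, and let $p\in[1,\infty)\setminus\{2\}$. We show that if their reduced $L^p$-operator algebras are isomorphic as complex algebras, then $\G$ and $\Hh$ are equivalent. No condition is placed on the norm of the isomorphism. For ample groupoids, this classifies the algebras up to stable isomorphism.

As an application, we show that $\Oo_2^p\otimes_p\Oo_2^p$ is not isomorphic to $\Oo_2^p$, which was previously known only for isometric isomorphisms. We also show that $L^p$-Cuntz--Krieger algebras are stably isomorphic exactly when the underlying shifts are flow equivalent, and we prove a similar statement for crossed products of Cantor minimal systems.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Banach algebra is called an $L^p$-operator algebra if it acts isometrically on some $L^p$-space. Many examples come from \'etale groupoids: completing $C_c(\G)$ in its regular representations on $\ell^p$-spaces produces the reduced algebra $F^p_\lambda(\G)$; see \cite{GL,CGT}. The $L^p$-Cuntz algebras $\Oo_n^p$ of Phillips \cite{Phi12} have this form, and so do his reduced crossed products by discrete groups acting on spaces \cite{Phi13}. For $p=2$ one obtains the reduced $C^*$-algebra, which may retain very little of $\G$. The best known instance is Elliott's theorem that $\Oo_2\otimes\Oo_2\cong\Oo_2$; see \cite{Ror94}.

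For $p\neq2$, the \emph{isometric} theory is rigid. Gardella and Thiel showed in \cite{GT} that the convolution algebras of a nontrivial group remember $|\frac1p-\frac12|$, and in \cite{GT2} that the reduced ones remember the group. Choi, Gardella and Thiel \cite{CGT} proved that a topologically principal groupoid can be recovered from the isometric isomorphism class of $F^p_\lambda(\G)$. They deduced that $\Oo_2^p\otimes_p\Oo_2^p$ is not isometrically isomorphic to $\Oo_2^p$, in answer to a question of Phillips. Hetland and Ortega \cite{HO} extended the reconstruction to twists, and Gardella and Gundelach \cite{GG} recently extended it to embeddings.

All of these results depend on contractivity. A contractive map preserves the invertible isometries and the hermitian elements, and these determine the groupoid. An isomorphism of Banach algebras preserves neither, as inner automorphisms already show. The following problem is therefore left open by \cite{CGT} and, as far as we know, by all later work:
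\begin{quote}
For $p\neq2$, is $\Oo_2^p\otimes_p\Oo_2^p$ isomorphic to $\Oo_2^p$ as a Banach algebra? More generally, how much of $\G$ is determined by the isomorphism class of a simple algebra $F^p_\lambda(\G)$?
\end{quote}
The algebras $\Oo_2^p\otimes_p\Oo_2^p$ and $\Oo_2^p$ are both simple, and $K$-theory does not separate them. Ara and Corti\~nas \cite{AC} proved that the Leavitt algebra $L_2$ is not isomorphic to $L_2\otimes L_2$. This does not decide the matter either, since an isomorphism of the completions need not preserve these dense subalgebras.

We solve this problem. Let $\G$ and $\Hh$ be minimal and effective, with infinite unit spaces, and let $p,q\in[1,\infty)$ be not both equal to $2$. In Theorem~\ref{thm:main} we prove that if $F^p_\lambda(\G)$ and $F^q_\lambda(\Hh)$ are isomorphic as complex algebras, then:
\begin{enumerate}
\item $p=q$; and
\item $\G$ and $\Hh$ have isomorphic reductions to nonempty open sets, and are therefore equivalent.
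\end{enumerate}
For ample groupoids, equivalence is thus a complete invariant of stable isomorphism (Corollary~\ref{cor:stable}). The passage in the other direction, from equivalent groupoids to Morita equivalent algebras, is studied in \cite{CDW}.

As an application, the tensor powers of $\Oo_2^p$ are pairwise nonisomorphic (Corollary~\ref{cor:cuntz}). Moreover, the Cuntz splice changes the isomorphism class of $\Oo_2^p$, and the crossed product of a Cantor minimal system detects whether its entropy is zero. Each of these three statements is false for $p=2$.

One step of our proof uses the rigidity of $L^p$-isometries, as in \cite{GT}. There, a representation is extended to a multiplier algebra and restricted to a commutative piece generated by isometries, which Lamperti's theorem \cite{Lam} forces to act spatially. We apply a form of this rigidity to the multiplier algebra $C_b(X)$ of the functions on the unit space $X$. The new point is that contractivity can be manufactured. If a bounded map is compressed along a vector at which it almost attains its norm, it becomes contractive and almost unital, and a quantitative form of Lamperti's theorem then applies to it.

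Here is a summary of the argument. Let $\varphi\colon F^p_\lambda(\G)\to F^q_\lambda(\Hh)$ be an isomorphism, with $q\neq2$, and let $Y$ be the unit space of $\Hh$.
\begin{enumerate}
\item[Step 1.] The map $\varphi$ is automatically continuous; see Proposition~\ref{prop:auto}.
\item[Step 2.] In each regular representation of $\Hh$, the spectral measure of $\varphi(C_0(X))$ is atomic. This already gives $p=q$; see Section~\ref{sec:atomic}.
\item[Step 3.] A suitable compression of $\varphi(C_0(X))$ is almost diagonal in operator norm; see Proposition~\ref{prop:compress}.
\item[Step 4.] Consequently, for a generic point of $Y$, the atoms lie on a single generic orbit of $\G$; see Theorem~\ref{thm:generic}.
\item[Step 5.] By a category argument, one atom can be followed continuously over an open subset of $Y$. The resulting map is a homeomorphism between open sets which conjugates the two groupoids; see Section~\ref{sec:main}.
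\end{enumerate}

The idea of reading a map of spaces from large matrix coefficients, used in Step~5, comes from the rigidity theory of Roe algebras \cite{SW}. Braga and Vignati \cite{BV} applied it to Banach algebra isomorphisms of $\ell^p$ uniform Roe algebras. Those algebras contain the rank one coordinate projections and a copy of $\ell^\infty$. Ours in general contain neither, which is why Steps~2 to~4 are needed.

\subsection{Notation}\label{subs:not}
Throughout, $\G$ and $\Hh$ are second countable, locally compact, Hausdorff \'etale groupoids, whose unit spaces $X$ and $Y$ are infinite. We assume that they are \emph{minimal} (every orbit is dense) and \emph{effective} (the interior of the isotropy is the unit space). In particular, all orbits are infinite.

The source and range maps are $s$ and $r$. We put $\G_x=s^{-1}(x)$, $[x]=r(\G_x)$ and $\G|_U=s^{-1}(U)\cap r^{-1}(U)$. An open bisection $S$ induces the homeomorphism $\alpha_S=r\circ(s|_S)^{-1}\colon s(S)\to r(S)$. A unit is \emph{free} if its isotropy group is trivial. Since $\G$ is covered by countably many open bisections, the saturation of a meager subset of $X$ is meager. For the same reason, effectiveness implies that the free units form a comeager set.

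A \emph{bump} at $\gamma\in\G$ is a function $a\in C_c(S)$, for some open bisection $S$, with $0\leq a\leq1$ and $a(\gamma)=1$. We write $a^*(\gamma')=a(\gamma'^{-1})$. A \emph{peak sequence} at $x\in X$ is a sequence of bumps at $x$ in $C_c(X)$ whose supports shrink to $\{x\}$. The conjugate exponent of $p$ is $p'$, and the pairing between $\ell^p$ and $\ell^{p'}$ is bilinear.

\section{Preliminaries}

This section fixes our description of the algebras and records some elementary facts about them. Here $p\in[1,\infty)$ is arbitrary.

\begin{df}
For $x\in X$, the \emph{regular representation} $\pi_x\colon C_c(\G)\to\B(\ell^p(\G_x))$ is given by
\[
(\pi_x(a)\xi)(\gamma)=\sum_{\gamma'\in\G_x}a(\gamma\gamma'^{-1})\xi(\gamma').
\]
The algebra $F^p_\lambda(\G)$ is the completion of $C_c(\G)$ in the norm $\|a\|=\sup_{x\in X}\|\pi_x(a)\|$.
\end{df}

We use the following standard facts without comment. Each $a\in F^p_\lambda(\G)$ is represented faithfully by a function in $C_0(\G)$, also denoted $a$, for which the above formula remains valid. The \emph{column} $a\delta_x:=\pi_x(a)\delta_x$ is the restriction of this function to $\G_x$. The map $x\mapsto\|a\delta_x\|$ is continuous, as one sees first for $a\in C_c(\G)$ and then by uniform approximation. Bumps have norm one and span a dense subspace. If $a$ is a bump at $\gamma\in\G_x$, then $a^*a\in C_c(X)$ takes the value $1$ at $x$, and
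\[
a\delta_x=\delta_\gamma,\qquad (a^*b)(x)=b(\gamma)\quad\text{for all } b\in F^p_\lambda(\G).
\]
The algebra $C_0(X)$ embeds isometrically, with $g\in C_0(X)$ acting as multiplication by $g\circ r$. We write $E(a)=a|_X\in C_0(X)$, so that $\pi_x(E(a))$ is the diagonal of the matrix $\pi_x(a)$. Finally, for $\gamma\in\G$, the invertible isometry
\[
R_\gamma\colon\ell^p(\G_{r(\gamma)})\to\ell^p(\G_{s(\gamma)}),\qquad R_\gamma\delta_{\gamma'}=\delta_{\gamma'\gamma},
\]
intertwines $\pi_{r(\gamma)}$ and $\pi_{s(\gamma)}$.

For an open set $W\subseteq X$, let $1_W$ denote multiplication by the indicator function of $r^{-1}(W)$ on any of the spaces $\ell^p(\G_x)$. For $a\in F^p_\lambda(\G)$ and $t\in\C$, set
\[
\|a-t\|_W=\sup_{x\in X}\|1_W(\pi_x(a)-t)1_W\|.
\]
If $k\in C_c(W)$ and $\|k\|_\infty\leq1$, then $\|kak-tk^2\|\leq\|a-t\|_W$.

Part~(2) of the next lemma is the $L^p$-version of excision of pure states \cite{AAP}.

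\begin{lma}\label{lma:basic}
Let $a\in F^p_\lambda(\G)$.
\begin{enumerate}
\item If $X_0\subseteq X$ is dense, then $\|a\|=\sup_{x\in X_0}\|\pi_x(a)\|$.
\item If $x$ is free, then $\|a-a(x)\|_W\to0$ as the open neighborhood $W$ shrinks to $x$.
\item If $x$ is free, then only scalars commute with $\pi_x(F^p_\lambda(\G))$.
\end{enumerate}
\end{lma}
\begin{proof}
(1). A finitely supported vector in $\ell^p(\G_x)$ has the form $v\delta_x$ with $v\in C_c(\G)$. For $x'\in X_0$ we have $\|av\delta_{x'}\|\leq\|\pi_{x'}(a)\|\|v\delta_{x'}\|$. Now let $x'\to x$ and use the continuity of column norms.

(2). We may assume that $a\in C_c(\G)$. The compact set $(r,s)(\supp(a)\setminus X)$ does not contain $(x,x)$, so it misses $W\times W$ when $W$ is small. For such $W$ we have $\|a-a(x)\|_W=\sup_{x'\in W}|a(x')-a(x)|$, which tends to zero.

(3). Since $r$ is injective on $\G_x$, each coordinate projection is the strong limit of the image of a peak sequence. An operator in the commutant is therefore diagonal. It is scalar because each $\delta_\gamma$ has the form $a\delta_x$.
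\end{proof}

\begin{lma}\label{lma:rows}
Let $\gamma_1,\ldots,\gamma_n\in\G_x$ have distinct ranges, and let $a_i$ be a bump at $\gamma_i$. Then there is a bump $f\in C_c(X)$ at $x$ such that the bumps $v_i=a_if$ satisfy $v_i^*v_j=0$ for $i\neq j$, and
\[
\Big\|\sum_it_iv_i\Big\|\leq\|t\|_p\quad\text{and}\quad\Big\|\sum_it_iv_i^*\Big\|\leq\|t\|_{p'}\qquad\text{for all } t\in\C^n.
\]
\end{lma}
\begin{proof}
Choose disjoint open neighborhoods $W_i$ of the points $r(\gamma_i)$, and take the support of $f$ so small that $r(\supp v_i)\subseteq W_i$ for all $i$. In every regular representation, $v_i$ and $v_i^*$ are contractions with $v_i=1_{W_i}v_i$ and $v_i^*=v_i^*1_{W_i}$. This gives the orthogonality and the first estimate. The second estimate follows from H\"older's inequality.
\end{proof}

\begin{prop}\label{prop:auto}
The algebra $F^p_\lambda(\G)$ is semisimple. Hence every algebra isomorphism from a Banach algebra onto $F^p_\lambda(\G)$ is bicontinuous.
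\end{prop}
\begin{proof}
Let $J$ be a nonzero ideal. A nonzero element of $J$ is nonzero at some arrow whose source $x$ is free. Multiplying on the left by a multiple of a suitable bump, we obtain $b\in J$ with $b(x)=1$. By Lemma~\ref{lma:basic}, there is an open neighborhood $W$ of $x$ with $\|b-1\|_W\leq1/2$. Choose bumps $k,k_0\in C_c(W)$ at $x$ with $kk_0=k_0$, and set $d=kbk-k^2$. Then $\|d\|\leq1/2$ and $(1+d)k_0=kbkk_0\in J$. Since $1+d$ is invertible in the unitization, we get $k_0\in J$. As $k_0$ is not quasinilpotent, $J$ is not the radical.

The last assertion is Johnson's theorem \cite{Joh} on the uniqueness of the complete norm of a semisimple Banach algebra.
\end{proof}

\section{Representations on \texorpdfstring{$\ell^q$}{lq} are atomic}\label{sec:atomic}

The goal of this section is to show that, for $q\neq2$, a bounded representation of $C_0(X)$ on $\ell^q$ has no continuous part. We begin by recalling the construction of spectral measures. It is valid on any weakly sequentially complete Banach space; see Section~XVII.2 of \cite{DS}.

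\begin{thm}\label{thm:borel}
Let $q\in[1,\infty)$, let $I$ be a countable set, and let $\rho\colon C_0(X)\to\B(\ell^q(I))$ be a bounded homomorphism. Then $\rho$ extends uniquely to a homomorphism $P$, defined on the bounded Borel functions on $X$, which takes bounded pointwise convergent sequences to strongly convergent ones. Moreover, $\|P\|=\|\rho\|$.
\end{thm}

For a Borel set $Z$, we write $P(Z)$ for the image of its indicator function. We call $x\in X$ an \emph{atom} of $P$ if $P(\{x\})\neq0$. The following consequence of classical Banach space theory is surely known, and we include its short proof.

\begin{prop}\label{prop:atomic}
In Theorem~\ref{thm:borel}, suppose that $q\neq2$. Then the set $Z$ of atoms of $P$ is countable, and $P(X\setminus Z)=0$.
\end{prop}
\begin{proof}
The matrix entries of $P$ are countably many complex measures on $X$, so $Z$ is countable. By passing to transposes, we may assume that $q<2$. In this case every bounded operator from a commutative $C^*$-algebra into $\ell^q$ is compact. Indeed, it is $2$-summing by Grothendieck's theorem \cite[Chapter~3]{DJT}, so it factors through a Hilbert space, and Pitt's theorem \cite[Section~2.1]{AK} applies.

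Suppose that $\xi=P(X\setminus Z)\xi$ is nonzero. The coordinates of the vector measure $P(\cdot)\xi$ have no atoms, so they are all absolutely continuous with respect to a single nonatomic probability measure $\nu$. Let $(g_n)_n$ be a sequence of $\{-1,1\}$-valued Borel functions which is orthonormal in $L^2(\nu)$. Then $\int g_nh\,d\nu\to0$ for all $h\in L^1(\nu)$, so $P(g_n)\xi\to0$ coordinatewise. Since $g\mapsto P(g)\xi$ is compact, the convergence holds in norm. This contradicts the identity $\xi=P(g_n)P(g_n)\xi$.
\end{proof}

\begin{lma}\label{lma:cov}
Let $\Pi\colon F^p_\lambda(\G)\to\B(\ell^q(I))$ be a bounded homomorphism, with $I$ countable, and let $P$ be the Borel extension of $\Pi|_{C_0(X)}$.
\begin{enumerate}
\item If $S$ is an open bisection, $a\in C_c(S)$ and $x\in s(S)$, then
\[
\Pi(a)P(\{x\})=P(\{\alpha_S(x)\})\Pi(a).
\]
\item For every $x\in X$, the idempotent $P([x])$ commutes with the range of $\Pi$.
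\end{enumerate}
\end{lma}
\begin{proof}
Let $a\in C_c(S)$, and choose $\chi\in C_c(s(S))$ equal to $1$ on $s(\supp a)$. Then $a\chi=a$, and $ga=a\,(\chi\cdot(g\circ\alpha_S))$ for $g\in C_0(X)$. By taking bounded pointwise limits, we obtain
\[
P(g)\Pi(a)=\Pi(a)P(\chi\cdot(g\circ\alpha_S))
\]
for every bounded Borel function $g$. Apply this to the indicator functions of $\{\alpha_S(x)\}$ and of $[x]$.
\end{proof}

An atom is all that is needed to recover the exponent. The argument is the one that Phillips used for Cuntz algebras in \cite{Phi12}.

\begin{prop}\label{prop:exponent}
Let $p,q\in[1,\infty)$ with $q\neq2$. If there is a nonzero bounded homomorphism $F^p_\lambda(\G)\to F^q_\lambda(\Hh)$, then $p=q$.
\end{prop}
\begin{proof}
Composing with a suitable regular representation gives a nonzero bounded homomorphism $\Pi\colon F^p_\lambda(\G)\to\B(\ell^q(I))$ with $I$ countable. Since $C_c(X)$ contains local units for $C_c(\G)$, the restriction of $\Pi$ to $C_0(X)$ is nonzero. By Proposition~\ref{prop:atomic}, there are $x\in X$ and a unit vector $\xi$ with $\Pi(g)\xi=g(x)\xi$ for all $g\in C_0(X)$.

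Choose $\gamma_1,\gamma_2,\ldots\in\G_x$ with distinct ranges, choose bumps $a_i$ at $\gamma_i$, and set $\xi_i=\Pi(a_i)\xi$. Fix $n$, and let $v_1,\ldots,v_n$ be as in Lemma~\ref{lma:rows}. Then $\Pi(v_i)\xi=\xi_i$ and $\Pi(v_i^*)\xi_j=\delta_{i,j}\xi$. For $t,t'\in\C^n$, it follows that
\[
\Big\|\sum_it_i\xi_i\Big\|\leq\|\Pi\|\|t\|_p\quad\text{and}\quad\Big|\sum_it_it_i'\Big|\leq\|\Pi\|\|t'\|_{p'}\Big\|\sum_it_i\xi_i\Big\|.
\]
Thus $\ell^p$ embeds isomorphically into $\ell^q$, and so $p=q$; see \cite[Section~2.1]{AK}.
\end{proof}

\begin{rem}
For $p>1$, transposition is an isometric \emph{anti}-isomorphism from $F^p_\lambda(\G)$ onto $F^{p'}_\lambda(\G)$. By Proposition~\ref{prop:exponent}, it cannot be replaced by an isomorphism when $p\neq2$. The statements about crossed products and conjugate exponents in Section~5 of the 2016 preprint version of \cite{GT} should accordingly be read in terms of anti-isomorphisms. We do not use them.
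\end{rem}

\section{Almost diagonal compressions}

From now on we fix $p\in[1,\infty)\setminus\{2\}$. The atoms found in the previous section could, a priori, all sit at points with nontrivial isotropy. In this section we rule this out for isomorphisms; see Theorem~\ref{thm:generic}.

By Lamperti's theorem, a norm continuous one-parameter group of isometries of $\ell^p$ is diagonal. Equivalently, hermitian operators on $\ell^p$ are diagonal; see \cite{Lum,Tam}. We need a version with errors, and the classical computation provides one. For $\xi\in\ell^p(I)$, let $\xi^\sharp$ be equal to $\overline{\xi}|\xi|^{p-2}$ on the support of $\xi$, and to zero elsewhere. Then $\langle\xi,\xi^\sharp\rangle=\|\xi\|^p$, and $\xi^\sharp$ has norm one in $\ell^{p'}(I)$ if $\|\xi\|=1$.

\begin{lma}\label{lma:herm}
There is a constant $C_p$ with the following property. If $T\in\B(\ell^p(I))$ satisfies $|\im\langle T\xi,\xi^\sharp\rangle|\leq\delta$ for all unit vectors $\xi$, then $\|T-\diag(T)\|\leq C_p\delta$.
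\end{lma}
\begin{proof}
Let $\xi$ and $\zeta$ be disjointly supported unit vectors, and set $\alpha=\langle T\zeta,\xi^\sharp\rangle$ and $\beta=\langle T\xi,\zeta^\sharp\rangle$. For $z\in\C$ with $|z|=t>0$, we have
\[
\langle T(\xi+z\zeta),(\xi+z\zeta)^\sharp\rangle=\langle T\xi,\xi^\sharp\rangle+t^p\langle T\zeta,\zeta^\sharp\rangle+z\alpha+\overline{z}t^{p-2}\beta.
\]
Taking imaginary parts and varying the argument of $z$, we get
\[
t\,|\alpha-t^{p-2}\overline{\beta}|\leq2\delta(1+t^p).
\]
The cases $t=1$ and $t=2$ together give $|\beta|\leq C\delta$, where $C=(5+2^p)/|2^{p-2}-1|$.

For $J\subseteq I$, let $e_J$ be the coordinate projection onto $\ell^p(J)$. Taking $\xi$ supported in $J$ and $\zeta$ proportional to $(1-e_J)T\xi$, we obtain $\|(1-e_J)Te_J\|\leq C\delta$. Now choose $J$ at random, including each point independently with probability $1/2$. The expected value of the matrix $(1-e_J)Te_J$ is $\frac14(T-\diag(T))$. Testing on finitely supported vectors, we conclude that $C_p=4C$ works.
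\end{proof}

The next proposition is the place where contractivity is recovered. Observe that the error in its conclusion is measured in operator norm, and that the set $V$ does not depend on $g$.

\begin{prop}\label{prop:compress}
Let $\rho\colon C_0(X)\to F^p_\lambda(\Hh)$ be a nonzero bounded linear map, and let $\ep>0$. Then there are $u\in C_0(X)$, elements $v,w\in F^p_\lambda(\Hh)$, and a nonempty open set $V\subseteq Y$, such that the map
\[
m\colon C_b(X)\to F^p_\lambda(\Hh),\qquad m(g)=w\rho(ug)v,
\]
satisfies $\|m(1)-1\|_V\leq\ep$, and $\|m(g)-E(m(g))\|_V\leq\ep\|g\|_\infty$ for all $g\in C_b(X)$.
\end{prop}
\begin{proof}
Since a scalar can be absorbed into $w$, we may assume that $\|\rho\|=1$. Fix $\delta\in(0,1)$ with $\delta\leq\ep$ and $3C_p\sqrt\delta\leq\ep$. Choose $u$ with $\|u\|_\infty\leq1$ and $\|\rho(u)\|>1-\delta$. By part~(1) of Lemma~\ref{lma:basic}, there are a free unit $y\in Y$ and finitely supported vectors $\zeta\in\ell^p(\Hh_y)$ and $\zeta'\in\ell^{p'}(\Hh_y)$, of norm at most one, such that
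\[
\langle\pi_y(\rho(u))\zeta,\zeta'\rangle\in(1-\delta,1].
\]
Let $h_1,\ldots,h_n$ enumerate the union of their supports. These arrows have distinct ranges, because $y$ is free. Let $v_1,\ldots,v_n$ be bumps at $h_1,\ldots,h_n$ as in Lemma~\ref{lma:rows}, and set
\[
v=\sum_i\zeta(h_i)v_i\quad\text{and}\quad w=\sum_i\zeta'(h_i)v_i^*.
\]
Then $\|v\|\leq1$ and $\|w\|\leq1$, so $m$ is contractive. Moreover, $m(1)(y)=\langle\pi_y(\rho(u))\zeta,\zeta'\rangle$. By part~(2) of Lemma~\ref{lma:basic}, there is an open neighborhood $V$ of $y$ with $\|m(1)-1\|_V\leq\delta$.

Let $y'\in Y$, and let $\xi\in1_V\ell^p(\Hh_{y'})$ be a unit vector. The functional $\omega(g)=\langle\pi_{y'}(m(g))\xi,\xi^\sharp\rangle$ on $C_b(X)$ is contractive, and $|\omega(1)-1|\leq\delta$. If $g$ is real valued with $\|g\|_\infty\leq1$, and $t$ is real, then
\[
1-\delta-t\im\omega(g)\leq\re\omega(1+itg)\leq\sqrt{1+t^2}\leq1+t^2/2.
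\]
With $t=\pm\sqrt\delta$, this gives $|\im\omega(g)|\leq\frac32\sqrt\delta$. Applying Lemma~\ref{lma:herm} to the compression of $\pi_{y'}(m(g))$ to $1_V\ell^p(\Hh_{y'})$, for every $y'$, we deduce that
\[
\|m(g)-E(m(g))\|_V\leq\tfrac32C_p\sqrt\delta\leq\ep/2.
\]
The general case follows by separating real and imaginary parts.
\end{proof}

For the rest of this section and in the next one, we fix a bicontinuous isomorphism
\[
\varphi\colon F^p_\lambda(\G)\to F^p_\lambda(\Hh),
\]
and we set $M=\max\{\|\varphi\|,\|\varphi^{-1}\|\}$. For $y\in Y$, let $P_y$ be the Borel extension of $\pi_y\circ\varphi|_{C_0(X)}$. For $x\in X$, let $Q_x$ be the Borel extension of $\pi_x\circ\varphi^{-1}|_{C_0(Y)}$. For $h\in\Hh$, the isometry $R_h$ intertwines $P_{r(h)}$ and $P_{s(h)}$. Every statement about $P$ has a counterpart for $Q$, obtained by exchanging $\varphi$ with $\varphi^{-1}$.

\begin{lma}\label{lma:orbit}
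If $y\in Y$ is free and $x$ is an atom of $P_y$, then $P_y([x])=1$. In particular, every atom of $P_y$ belongs to $[x]$.
\end{lma}
\begin{proof}
By Lemma~\ref{lma:cov} and the surjectivity of $\varphi$, the nonzero idempotent $P_y([x])$ commutes with $\pi_y(F^p_\lambda(\Hh))$. Now use part~(3) of Lemma~\ref{lma:basic}.
\end{proof}

\begin{thm}\label{thm:generic}
Let $N\subseteq X$ be meager. Then there is a comeager set of free units $y\in Y$ for which there exists $x\in X$ with $[x]\cap N=\emptyset$ and $P_y([x])=1$.
\end{thm}
\begin{proof}
Let $K_1\subseteq K_2\subseteq\cdots$ be closed, nowhere dense sets whose union $K$ contains the saturation of $N$. By Proposition~\ref{prop:atomic} and Lemma~\ref{lma:orbit}, it suffices to show that
\[
D=\{y\in Y\colon P_y(X\setminus K)=0\}
\]
is meager. Assume that it is not. Fix $\ep>0$ with $2M^2\ep<1-\ep$, and apply Proposition~\ref{prop:compress} to $\varphi|_{C_0(X)}$ to obtain $u$, $v$, $w$, $V$ and $m$. The set $D$ is invariant, so by minimality it is the saturation of $D\cap V$. Hence $D\cap V$ is not meager.

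For $n\in\N$, consider the closed set
\[
F_n=\{y\in Y\colon|m(g)(y)|\leq\ep\|g\|_\infty\text{ for all }g\in C_c(X\setminus K_n)\}.
\]
The functional $g\mapsto m(g)(y)=\langle\pi_y(w)P_y(ug)v\delta_y,\delta_y\rangle$ is integration against a finite measure on $X$, and this measure is concentrated on $K$ when $y\in D$. Thus the sets $F_n$ cover $D$. It follows that, for some $n$, the set $F_n\cap V$ contains a nonempty open set $V'$. Choose a bump $k\in C_c(V')$. For $g\in C_c(X\setminus K_n)$ with $\|g\|_\infty\leq1$, we have
\[
\|km(g)k\|\leq\|m(g)-E(m(g))\|_V+\|k^2E(m(g))\|_\infty\leq2\ep.
\]
With $a_1=\varphi^{-1}(kw)u$ and $a_2=\varphi^{-1}(vk)$, this implies that $\|a_1ga_2\|\leq2M\ep$.

Choose functions $g_j\in C_c(X\setminus K_n)$, with $0\leq g_j\leq1$, which converge to $1$ at every point of $X\setminus K_n$. If the orbit of $x$ misses $K_n$, then $\pi_x(g_j)\to1$ strongly, and hence $\|\pi_x(a_1a_2)\|\leq2M\ep$. Such points $x$ are dense in $X$, so $\|a_1a_2\|\leq2M\ep$ by part~(1) of Lemma~\ref{lma:basic}. Therefore
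\[
1-\ep\leq\|km(1)k\|=\|\varphi(a_1a_2)\|\leq2M^2\ep,
\]
contrary to the choice of $\ep$.
\end{proof}

\section{Recovering the groupoid}\label{sec:main}

In this section we prove the main result, Theorem~\ref{thm:main}. The two unit spaces will be compared by means of the coefficients
\[
c(x,y)=\langle P_y(\{x\})\delta_y,\delta_y\rangle\quad\text{and}\quad c'(x,y)=\langle Q_x(\{y\})\delta_x,\delta_x\rangle,
\]
defined for $x\in X$ and $y\in Y$. We first show that they agree at free units.

\begin{lma}\label{lma:match}
Let $x\in X$ and $y\in Y$ be free, and suppose that $c(x,y)\neq0$. Then $c'(x,y)=c(x,y)$, and $P_y(\{x\})$ has rank one.
\end{lma}
\begin{proof}
Write $c=c(x,y)$, $c'=c'(x,y)$ and $e=P_y(\{x\})$. Let $d$ be the coordinate projection onto $\C\delta_y$, so that $ded=cd$. Choose peak sequences $(f_n)_n$ at $x$ and $(k_n)_n$ at $y$.

For $a\in F^p_\lambda(\G)$, part~(2) of Lemma~\ref{lma:basic} gives $\|f_naf_n-a(x)f_n^2\|\to0$. Applying $\pi_y\circ\varphi$ and taking strong limits, we get
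\[
e\,\pi_y(\varphi(a))\,e=a(x)e.
\]
Now take $a=\varphi^{-1}(k_n)$. Since $y$ is free, $\pi_y(k_n)\to d$ strongly. Since also $\varphi^{-1}(k_n)(x)\to c'$, we obtain $ede=c'e$. Hence $c^2d=d(ede)d=c'cd$, which shows that $c'=c$. Finally, $e=c^{-1}ede$ has rank one.
\end{proof}

Next, we single out the points of $Y$ near which the atoms do not break up. Fix a countable family $\mathcal F$ of bumps in $C_c(X)$ such that, for each $x\in X$ and each neighborhood $W$ of $x$, some member of $\mathcal F$ is supported in $W$ and equal to $1$ near $x$. For $f\in\mathcal F$ and rational $\ep>0$, let $\Gamma(f,\ep)$ be the set of pairs $(x,y)\in\supp(f)\times Y$ such that
\begin{equation}\label{eq:eigen}
\|\varphi(gf)\delta_y-g(x)\varphi(f)\delta_y\|\leq\ep\|g\|_\infty\qquad\text{for all }g\in C_0(X).
\end{equation}
For fixed $g$, the left-hand side is jointly continuous in $(x,y)$, so $\Gamma(f,\ep)$ is closed. Since $\supp(f)$ is compact, the projection $F(f,\ep)$ of this set to $Y$ is closed as well.

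\begin{df}
A point of $Y$ is \emph{regular} for $\varphi$ if it is free and does not lie on the boundary of any of the sets $F(f,\ep)$.
\end{df}

The boundary of a closed set is nowhere dense, so the regular points form a comeager set.

\begin{lma}\label{lma:section}
Let $y_0\in Y$ be regular for $\varphi$, let $x_0\in X$, and suppose that $c=c(x_0,y_0)$ is nonzero. Let $\ep\in(0,|c|/4)$ be rational. Then there are $f\in\mathcal F$, open neighborhoods $U_0$ of $x_0$ and $V$ of $y_0$, and a continuous map $\tau\colon V\to U_0$ with $\tau(y_0)=x_0$, such that the following hold for all $y\in V$, with $\xi_y=P_y(\{\tau(y)\})\delta_y$:
\begin{enumerate}
\item[(a)] $\|\xi_y-\varphi(f)\delta_y\|\leq\ep$;
\item[(b)] $\|1_V\xi_y-c\delta_y\|\leq2\ep$;
\item[(c)] $\tau(y)$ is the unique point $x\in U_0$ with $|c(x,y)|>\ep$.
\end{enumerate}
These conditions persist when $V$ is replaced by a smaller open neighborhood of $y_0$.
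\end{lma}
\begin{proof}
Choose a peak sequence $(f_n)_n$ at $x_0$ in $\mathcal F$, with each $f_n$ equal to $1$ near $x_0$. For $g\in C_0(X)$, we have
\[
\varphi(gf_n)\delta_{y_0}-g(x_0)\varphi(f_n)\delta_{y_0}=P_{y_0}(g-g(x_0))\big(P_{y_0}(f_n)-P_{y_0}(\{x_0\})\big)\delta_{y_0}.
\]
The right-hand side tends to zero, uniformly for $\|g\|_\infty\leq1$. In addition, $\varphi(f_n)(y_0)\to c$. We can thus fix $f=f_n$ with $(x_0,y_0)\in\Gamma(f,\ep)$ and $|\varphi(f)(y_0)-c|<\ep$. By regularity and part~(2) of Lemma~\ref{lma:basic}, there is an open neighborhood $V\subseteq F(f,\ep)$ of $y_0$ with $\|\varphi(f)-c\|_V\leq\ep$. In particular,
\begin{equation}\label{eq:col}
\|1_V\varphi(f)\delta_y-c\delta_y\|\leq\ep\qquad\text{for all }y\in V.
\end{equation}

Let $y\in V$, and let $x$ satisfy $(x,y)\in\Gamma(f,\ep)$. In \eqref{eq:eigen}, let $g$ run through a peak sequence at $x$, and then through one at a point $x'\neq x$. In the limit, we obtain
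\begin{equation}\label{eq:two}
\|f(x)P_y(\{x\})\delta_y-\varphi(f)\delta_y\|\leq\ep\quad\text{and}\quad\|f(x')P_y(\{x'\})\delta_y\|\leq\ep.
\end{equation}
By \eqref{eq:col} and \eqref{eq:two}, we have $|f(x)c(x,y)|\geq|c|-2\ep>\ep$, whereas $|f(x')c(x',y)|\leq\ep$ for all $x'\neq x$. Hence $x$ is determined by $y$, and we call it $\tau(y)$. The map $\tau$ has closed graph and takes values in a compact set, so it is continuous. Clearly $\tau(y_0)=x_0$.

Let $U_0$ be the interior of $f^{-1}(\{1\})$, and shrink $V$ so that $\tau(V)\subseteq U_0$. Conditions (a), (b) and (c) now follow from \eqref{eq:col} and \eqref{eq:two}. The last assertion is clear.
\end{proof}

We can now prove our main theorem. Its statement repeats the standing assumptions of Section~\ref{subs:not}.

\begin{thm}\label{thm:main}
Let $\G$ and $\Hh$ be minimal, effective, second countable, locally compact Hausdorff \'etale groupoids, with infinite unit spaces $X$ and $Y$. Let $p,q\in[1,\infty)$ be not both equal to $2$, and suppose that $F^p_\lambda(\G)$ and $F^q_\lambda(\Hh)$ are isomorphic as complex algebras. Then $p=q$, and there are nonempty open sets $U\subseteq X$ and $V\subseteq Y$ such that $\G|_U\cong\Hh|_V$ as topological groupoids. In particular, $\G$ and $\Hh$ are equivalent.
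\end{thm}
\begin{proof}
Let $\varphi$ be an isomorphism. It is bicontinuous by Proposition~\ref{prop:auto}. Proposition~\ref{prop:exponent}, applied to $\varphi$ or to $\varphi^{-1}$, shows that $p=q\neq2$. We may therefore use the notation introduced above.

By Theorem~\ref{thm:generic}, there is a comeager set $Y_*$ of points $y\in Y$, regular for $\varphi$, such that $P_y([x])=1$ for some orbit $[x]$ consisting of points that are regular for $\varphi^{-1}$. Define $X_*\subseteq X$ symmetrically. Fix $y_0\in Y_*$. Since $\sum_xc(x,y_0)=1$, there is a point $x_0$, necessarily regular for $\varphi^{-1}$, such that $c=c(x_0,y_0)$ is nonzero. By Lemma~\ref{lma:match}, we also have $c'(x_0,y_0)=c$. Set $\kappa=|c|^2/(2M^2)$, and fix a rational number $\ep\in(0,|c|/4)$ with
\begin{equation}\label{eq:eps}
\Big(M+\frac{4M^2}{|c|}\Big)\ep\leq\frac\kappa4.
\end{equation}
Lemma~\ref{lma:section}, applied to $\varphi$, gives $f\in\mathcal F$ and a map $\tau\colon V_1\to U_0$ with $\tau(y_0)=x_0$. Applied to $\varphi^{-1}$, it gives a map $\sigma\colon U_1\to V_0$ with $\sigma(x_0)=y_0$.

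\textbf{Claim 1:} There are open neighborhoods $U\subseteq U_1$ of $x_0$ and $V\subseteq V_1$ of $y_0$ such that $\tau\colon V\to U$ is a homeomorphism with inverse $\sigma$.

Set $V_2=V_0\cap V_1\cap\tau^{-1}(U_1)$, and let $y\in V_2\cap Y_*$. By condition (c) for $\tau$, we have $|c(\tau(y),y)|>\ep$. Thus $\tau(y)$ is an atom of $P_y$, and so it is free. Lemma~\ref{lma:match} gives $|c'(\tau(y),y)|>\ep$, and then $\sigma(\tau(y))=y$ by condition (c) for $\sigma$. Since $Y_*$ is dense, $\sigma\circ\tau$ is the identity on $V_2$. In the same way, using $X_*$, the map $\tau\circ\sigma$ is the identity on $U_2=U_0\cap U_1\cap\sigma^{-1}(V_1)$. The sets $V=V_2\cap\tau^{-1}(U_2)$ and $U=U_2\cap\sigma^{-1}(V_2)$ are as required.

From now on we use conditions (a), (b) and (c) with these smaller neighborhoods. By (b), we have
\begin{equation}\label{eq:xi}
|c|/2\leq\|\xi_y\|\leq M\qquad\text{for all }y\in V.
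\end{equation}
Fix $\gamma\in\G|_U$ and an open bisection $S\subseteq\G|_U$ containing it. Choose a bump $a\in C_c(S)$ which equals $1$ on an open neighborhood $S_0$ of $\gamma$. Set
\[
W=\sigma(s(S_0)),\qquad\theta=\sigma\circ\alpha_S\circ\tau\colon W\to V,\qquad b=\varphi(af).
\]

\textbf{Claim 2:} For every $y\in W\cap Y_*$, there is an arrow $h\in\Hh_y$ with $r(h)=\theta(y)$ and $|b(h)|\geq3\kappa/4$, and every other arrow $h'\in\Hh_y$ with $r(h')\in V$ satisfies $|b(h')|\leq\kappa/4$.

Set $x=\tau(y)$, $x'=\alpha_S(x)$ and $y'=\sigma(x')=\theta(y)$. As in Claim~1, the point $x$ is free and $c'(x,y)\neq0$, so $y$ is an atom of $Q_x$. By condition (c) for $\sigma$, the point $y'$ is an atom of $Q_{x'}$. Since $x'\in[x]$, it is also an atom of $Q_x$. Lemma~\ref{lma:orbit}, applied to $\varphi^{-1}$, shows that $y'\in[y]$. Let $h$ be the arrow with source $y$ and range $y'$.

The points $x'$ and $y'$ are free, and $c(x',y')\neq0$ because $x'=\tau(y')$. By Lemma~\ref{lma:match}, the range of $P_{y'}(\{x'\})$ is spanned by $\xi_{y'}$. Hence the range of $P_y(\{x'\})$ is spanned by $R_h\xi_{y'}$. Write $\Pi=\pi_y\circ\varphi$. By part~(1) of Lemma~\ref{lma:cov}, there is $t\in\C$ with
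\[
\Pi(a)\xi_y=tR_h\xi_{y'}.
\]
Since $\Pi(a^*)\Pi(a)\xi_y=(a^*a)(x)\xi_y=\xi_y$, we have $M^{-1}\|\xi_y\|\leq\|\Pi(a)\xi_y\|\leq M\|\xi_y\|$. Together with \eqref{eq:xi}, this gives
\[
\frac{|c|}{2M^2}\leq|t|\leq\frac{2M^2}{|c|}.
\]
Now $b\delta_y=\Pi(a)\varphi(f)\delta_y$. Using (a) at $y$, then (b) at $y'$, and finally \eqref{eq:eps}, we get
\begin{align*}
\|1_Vb\delta_y-tc\delta_h\|&\leq\|\Pi(a)(\varphi(f)\delta_y-\xi_y)\|+|t|\,\|R_h(1_V\xi_{y'}-c\delta_{y'})\|\\
&\leq M\ep+2|t|\ep\leq\kappa/4.
\end{align*}
Since $|tc|\geq\kappa$, the claim follows.

\textbf{Claim 3:} Near the point $y_1=\sigma(s(\gamma))$, the map $\theta$ is induced by an open bisection of $\Hh|_V$.

Consider the open set
\[
T=\{h\in\Hh\colon s(h)\in W,\ r(h)\in V,\ |b(h)|>\kappa/2\}.
\]
By Claim~2, the identity $r(h)=\theta(s(h))$ holds for all $h\in T$ with $s(h)\in Y_*$. Such arrows are dense in $T$, since $s$ is open. The identity therefore holds on all of $T$.

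Choose points $z_n\in W\cap Y_*$ converging to $y_1$, and let $h_n\in\Hh_{z_n}$ be the arrows given by Claim~2. Since $b\in C_0(\Hh)$ and $|b(h_n)|\geq3\kappa/4$, a subsequence converges to some $h\in\Hh$. Then $s(h)=y_1$, $r(h)=\theta(y_1)\in V$ and $|b(h)|\geq3\kappa/4$, so $h\in T$. Any open bisection contained in $T$ and containing $h$ induces $\theta$ near $y_1$. This proves the claim.

We have shown that conjugation by $\tau$ takes the germs of the maps $\alpha_S$, for open bisections $S$ of $\G|_U$, to germs of the corresponding maps for $\Hh|_V$. The same argument for $\varphi^{-1}$ gives the reverse inclusion. An effective \'etale groupoid is canonically isomorphic, as a topological groupoid, to the groupoid of these germs; see Section~3 of \cite{Ren}. Hence $\G|_U\cong\Hh|_V$.

Finally, $U$ meets every orbit by minimality, so $s^{-1}(U)$ is an equivalence between $\G$ and $\G|_U$. Likewise, $\Hh$ is equivalent to $\Hh|_V$.
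\end{proof}

\section{Applications to Cuntz algebras and crossed products}

We continue to assume that $p\in[1,\infty)\setminus\{2\}$. The word ``isomorphic'' refers to isomorphism of complex algebras.

Products of minimal, effective groupoids are again minimal and effective. The regular representations of $\G\times\Hh$ are the tensor products $\pi_x\otimes\pi_y$, so $F^p_\lambda(\G\times\Hh)$ is the spatial tensor product $F^p_\lambda(\G)\otimes_pF^p_\lambda(\Hh)$ formed in the regular representations. Let $\mathcal R=\N\times\N$ be the pair groupoid. We call $F^p_\lambda(\G\times\mathcal R)$ the \emph{stabilization} of $F^p_\lambda(\G)$; it is the closure of the finite matrices over $F^p_\lambda(\G)$. Two such algebras are \emph{stably isomorphic} if their stabilizations are isomorphic. Recall that $\G$ is \emph{ample} if $X$ is totally disconnected.

\begin{cor}\label{cor:stable}
Suppose that $\G$ and $\Hh$ are ample. Then the following are equivalent:
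\begin{enumerate}
\item $F^p_\lambda(\G)$ and $F^p_\lambda(\Hh)$ are stably isomorphic;
\item their stabilizations are isometrically isomorphic;
\item $\G$ and $\Hh$ are equivalent.
\end{enumerate}
These conditions hold whenever $F^p_\lambda(\G)$ and $F^p_\lambda(\Hh)$ are isomorphic.
\end{cor}
\begin{proof}
Since $\G\times\mathcal R$ is equivalent to $\G$, Theorem~\ref{thm:main} shows that (1) implies (3). Equivalent ample groupoids with $\sigma$-compact unit spaces satisfy $\G\times\mathcal R\cong\Hh\times\mathcal R$, by a theorem of Carlsen, Ruiz and Sims \cite{CRS}. Thus (3) implies (2), which trivially implies (1). The last assertion is Theorem~\ref{thm:main}.
\end{proof}

Let $T$ be a finite irreducible $\{0,1\}$-matrix which is not a permutation matrix, and let $\G_T$ be the groupoid of the associated one-sided shift of finite type. It is ample, minimal and effective. Its isotropy group is isomorphic to $\Z$ at eventually periodic sequences, and is trivial elsewhere. We write $\Oo_T^p=F^p_\lambda(\G_T)$. When $T$ is the $n\times n$ matrix of ones, this is Phillips' algebra $\Oo_n^p$, and the spatial tensor products of these algebras are the algebras of the product groupoids; see \cite{GL,CGT}. The following answers the question from the introduction.

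\begin{cor}\label{cor:cuntz}
Let $n_1,\ldots,n_k,m_1,\ldots,m_l\geq2$. If
\[
\Oo_{n_1}^p\otimes_p\cdots\otimes_p\Oo_{n_k}^p\quad\text{and}\quad\Oo_{m_1}^p\otimes_p\cdots\otimes_p\Oo_{m_l}^p
\]
are isomorphic, or stably isomorphic, then $k=l$. In particular, $\Oo_2^p\otimes_p\Oo_2^p$ is not isomorphic to $\Oo_2^p$.
\end{cor}
\begin{proof}
By Corollary~\ref{cor:stable}, the two product groupoids are equivalent, so they have the same isotropy groups up to isomorphism. The largest rank of an isotropy group is $k$ for the first and $l$ for the second.
\end{proof}

\begin{cor}\label{cor:ck}
Let $T_1$ and $T_2$ be matrices as above. Then $\Oo_{T_1}^p$ and $\Oo_{T_2}^p$ are stably isomorphic if and only if the two-sided shifts of $T_1$ and $T_2$ are flow equivalent. In particular, $\det(1-T)$ is an invariant of the isomorphism class of $\Oo_T^p$.
\end{cor}
\begin{proof}
The groupoids $\G_{T_1}$ and $\G_{T_2}$ are equivalent if and only if the two-sided shifts are flow equivalent \cite{MM,CEOR}, and $\det(1-T)$ is invariant under flow equivalence \cite{PS}. Now apply Corollary~\ref{cor:stable}.
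\end{proof}

\begin{eg}
The matrix defining $\Oo_2^p$ and its Cuntz splice are
\[
\begin{pmatrix}1&1\\1&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&1&0&0\\1&1&1&0\\0&1&1&1\\0&0&1&1\end{pmatrix}.
\]
The corresponding values of $\det(1-T)$ are $-1$ and $1$, so the two $L^p$-operator algebras are not isomorphic. The two $C^*$-algebras are isomorphic, by a theorem of R{\o}rdam \cite{Ror95}.
\end{eg}

We turn to crossed products. For a minimal homeomorphism $h$ of an infinite compact metric space $X$, the algebra $F^p_\lambda(\Z,X,h)$ of \cite{Phi13} is the reduced algebra of the transformation groupoid; see \cite{CGT}. Two homeomorphisms are \emph{flip conjugate} if one is conjugate to the other or to its inverse.

\begin{cor}\label{cor:cantor}
Let $h_1$ and $h_2$ be minimal homeomorphisms of the Cantor set $X$. Then $F^p_\lambda(\Z,X,h_1)$ and $F^p_\lambda(\Z,X,h_2)$ are stably isomorphic if and only if there are nonempty clopen sets $U_1,U_2\subseteq X$ such that the first return maps of $h_1$ to $U_1$ and of $h_2$ to $U_2$ are flip conjugate. In this case, $h_1$ has zero topological entropy if and only if $h_2$ does.
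\end{cor}
\begin{proof}
The transformation groupoids are equivalent if and only if they have isomorphic reductions to nonempty clopen sets \cite{CRS}. These reductions are the transformation groupoids of the first return maps. By Boyle's theorem (see Section~2 of \cite{GPS}), two Cantor minimal systems have isomorphic transformation groupoids if and only if they are flip conjugate. The first assertion thus follows from Corollary~\ref{cor:stable}. The second follows from Abramov's formula and the variational principle.
\end{proof}

By contrast, Boyle and Handelman \cite{BH} constructed Cantor minimal systems of positive entropy that are strongly orbit equivalent to the dyadic odometer. By \cite{GPS}, their crossed product $C^*$-algebras are isomorphic to that of the odometer, which has zero entropy. Corollary~\ref{cor:cantor} shows that the corresponding $L^p$-crossed products are not isomorphic to that of the odometer for any $p\neq2$.

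The isometric theorem of \cite{CGT} recovers the groupoid up to isomorphism and does not require minimality. Theorem~\ref{thm:main} recovers a minimal groupoid up to equivalence, which by Corollary~\ref{cor:stable} is all that the stable isomorphism class can see in the ample case. We do not know how much more the algebra itself determines.

\begin{qst}
Suppose that $X$ and $Y$ are Cantor sets and that $F^p_\lambda(\G)$ and $F^p_\lambda(\Hh)$ are isomorphic. Must $\G$ and $\Hh$ be isomorphic?
\end{qst}

\begin{thebibliography}{99}

\bibitem{AAP} C.~A. Akemann, J.~Anderson and G.~K. Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. \textbf{38} (1986), 1239--1260.

\bibitem{AK} F.~Albiac and N.~J. Kalton, \emph{Topics in Banach space theory}, Springer, 2006.

\bibitem{AC} P.~Ara and G.~Corti\~nas, \emph{Tensor products of Leavitt path algebras}, Proc. Amer. Math. Soc. \textbf{141} (2013), 2629--2639.

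\bibitem{BH} M.~Boyle and D.~Handelman, \emph{Entropy versus orbit equivalence for minimal homeomorphisms}, Pacific J. Math. \textbf{164} (1994), 1--13.

\bibitem{BV} B.~M. Braga and A.~Vignati, \emph{On the uniform Roe algebra as a Banach algebra and embeddings of $\ell_p$ uniform Roe algebras}, Bull. Lond. Math. Soc. \textbf{52} (2020), 853--870.

\bibitem{CEOR} T.~M. Carlsen, S.~Eilers, E.~Ortega and G.~Restorff, \emph{Flow equivalence and orbit equivalence for shifts of finite type and isomorphism of their groupoids}, J. Math. Anal. Appl. \textbf{469} (2019), 1088--1110.

\bibitem{CRS} T.~M. Carlsen, E.~Ruiz and A.~Sims, \emph{Equivalence and stable isomorphism of groupoids, and diagonal-preserving stable isomorphisms of graph $C^*$-algebras and Leavitt path algebras}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1581--1592.

\bibitem{CGT} Y.~Choi, E.~Gardella and H.~Thiel, \emph{Rigidity results for $L^p$-operator algebras and applications}, Adv. Math. \textbf{452} (2024), 109747.

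\bibitem{CDW} Y.~C. Chung, A.~Delf\'in and Z.~Wang, \emph{Morita equivalence for $L^p$-operator algebras associated with \'etale groupoids}, preprint, arXiv:2609.39031.

\bibitem{DJT} J.~Diestel, H.~Jarchow and A.~Tonge, \emph{Absolutely summing operators}, Cambridge University Press, 1995.

\bibitem{DS} N.~Dunford and J.~T. Schwartz, \emph{Linear operators. Part III: Spectral operators}, Wiley, 1971.

\bibitem{GG} E.~Gardella and J.~Gundelach, \emph{Embeddings of $L^p$-operator algebras}, preprint, arXiv:2601.15204.

\bibitem{GL} E.~Gardella and M.~Lupini, \emph{Representations of \'etale groupoids on $L^p$-spaces}, Adv. Math. \textbf{318} (2017), 233--278.

\bibitem{GT} E.~Gardella and H.~Thiel, \emph{Representations of $p$-convolution algebras on $L^q$-spaces}, Trans. Amer. Math. Soc. \textbf{371} (2019), 2207--2236.

\bibitem{GT2} E.~Gardella and H.~Thiel, \emph{Isomorphisms of algebras of convolution operators}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 1433--1471.

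\bibitem{GPS} T.~Giordano, I.~F. Putnam and C.~F. Skau, \emph{Topological orbit equivalence and $C^*$-crossed products}, J. Reine Angew. Math. \textbf{469} (1995), 51--111.

\bibitem{HO} E.~V. Hetland and E.~Ortega, \emph{Rigidity of twisted groupoid $L^p$-operator algebras}, J. Funct. Anal. \textbf{285} (2023), 110037.

\bibitem{Joh} B.~E. Johnson, \emph{The uniqueness of the (complete) norm topology}, Bull. Amer. Math. Soc. \textbf{73} (1967), 537--539.

\bibitem{Lam} J.~Lamperti, \emph{On the isometries of certain function-spaces}, Pacific J. Math. \textbf{8} (1958), 459--466.

\bibitem{Lum} G.~Lumer, \emph{On the isometries of reflexive Orlicz spaces}, Ann. Inst. Fourier \textbf{13} (1963), 99--109.

\bibitem{MM} K.~Matsumoto and H.~Matui, \emph{Continuous orbit equivalence of topological Markov shifts and Cuntz--Krieger algebras}, Kyoto J. Math. \textbf{54} (2014), 863--877.

\bibitem{PS} B.~Parry and D.~Sullivan, \emph{A topological invariant of flows on $1$-dimensional spaces}, Topology \textbf{14} (1975), 297--299.

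\bibitem{Phi12} N.~C. Phillips, \emph{Analogs of Cuntz algebras on $L^p$ spaces}, preprint, arXiv:1201.4196.

\bibitem{Phi13} N.~C. Phillips, \emph{Crossed products of $L^p$ operator algebras and the K-theory of Cuntz algebras on $L^p$ spaces}, preprint, arXiv:1309.6406.

\bibitem{Ren} J.~Renault, \emph{Cartan subalgebras in $C^*$-algebras}, Irish Math. Soc. Bull. \textbf{61} (2008), 29--63.

\bibitem{Ror94} M.~R{\o}rdam, \emph{A short proof of Elliott's theorem: $\Oo_2\otimes\Oo_2\cong\Oo_2$}, C. R. Math. Rep. Acad. Sci. Canada \textbf{16} (1994), 31--36.

\bibitem{Ror95} M.~R{\o}rdam, \emph{Classification of Cuntz--Krieger algebras}, $K$-Theory \textbf{9} (1995), 31--58.

\bibitem{SW} J.~\v{S}pakula and R.~Willett, \emph{On rigidity of Roe algebras}, Adv. Math. \textbf{249} (2013), 289--310.

\bibitem{Tam} K.~W. Tam, \emph{Isometries of certain function spaces}, Pacific J. Math. \textbf{31} (1969), 233--246.

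\end{thebibliography}

\end{document}
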